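\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{defn}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\mathsf e}
\newcommand{\f}{\mathsf f}
\newcommand{\bb}{\mathsf b}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\adeg}{\wh{\deg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\title{\bf The Arithmetic Standard Conjectures for Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

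\begin{abstract}
Let $G$ be the grassmannian of $r$-planes in $N$-space over $\Spec\Z$, and
let $\ov M$ be a hermitian line bundle on $G$ with positive curvature. We
prove that the arithmetic hard Lefschetz and Hodge index statements hold for
$(G,\ov M)$ in all codimensions if and only if the height of $G$ relative to
$\ov M$ is positive. No symmetry of the metric is assumed. This establishes
the standard conjectures of Gillet and Soul\'e for every arithmetically
ample line bundle on every grassmannian. The main step is a rearrangement
inequality for exterior powers of representations of $SU(2)$, which we prove
using total positivity. The results extend to products of grassmannians.
\end{abstract}

\section{Introduction}

The arithmetic Chow ring of an arithmetic variety of relative dimension $d$
is expected to behave like the cohomology of a projective manifold of
dimension $d+1$. The central expression of this idea is the arithmetic
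analogue of Grothendieck's standard conjectures, due to Gillet and Soul\'e
[GS2]. Let $X$ be regular, projective and flat over $\Z$, let $\ov M$ be an
arithmetically ample line bundle on $X$, and set $\wh L=\wh c_1(\ov M)$. In
the precise form of [So], \S 5.3, the conjectures assert that for
$2p\leq d+1$:

\medskip\noindent
(HL) the map $\wh L^{d+1-2p}:\wh{CH}^p(X)_\R\to\wh{CH}^{d+1-p}(X)_\R$ is an
isomorphism;

\smallskip\noindent
(HI) if $0\neq x\in\wh{CH}^p(X)_\R$ and $\wh L^{d+2-2p}x=0$, then
$(-1)^p\,\adeg(x^2\wh L^{d+1-2p})>0$.

\medskip

For divisors (HI) is a theorem of Faltings, Hriljac and Moriwaki (see [Mo]).
In higher codimension the natural test cases are grassmannians and flag
varieties, whose arithmetic intersections were computed by Maillot [Ma] and
Tamvakis [T]. K\"unnemann [K] proved the conjectures for projective space.
K\"unnemann and Maillot [KM] and Takeda [Tk] proved them for grassmannians
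after multiplying the metric by a sufficiently small constant. The closest
earlier result is that of Kresch and Tamvakis [KT], who treated the
grassmannian of lines with its standard metric by estimating Racah
polynomials.

In this article we settle the conjectures for all grassmannians and all
metrics. Let $G=G(r,N)$ parametrize $r$-planes in $N$-space, so that
$d=r(N-r)$, and let $\ov M$ be any hermitian line bundle on $G$ whose first
Chern form $\om$ is positive. Our main result (Theorem \ref{main}) is that
{\em {\rm (HL)} and {\rm (HI)} hold for all $p$ if and only if the height
$\adeg(\wh L^{d+1})$ is positive}. This condition is weaker than arithmetic
ampleness, and it allows points of negative height.

The result comes from an inequality. To each nonzero primitive cohomology
class $\alpha$ we attach a normalized height $h_\alpha(\ov M)$, and the
conjectures follow once all these numbers are positive. For $\alpha=1$ one
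gets the usual normalized height of $G$. We show (Theorem \ref{ineq}) that
\[
h_\alpha(\ov M)\geq h_1(\ov M)\qquad\mbox{for all $\alpha$ and all $\ov M$.}
\]

The proof has three parts. First, $h_\alpha-h_1$ is convex along geodesics
in the space of K\"ahler metrics, so it is smallest at the standard metric.
Second, for that metric the numbers $h_\alpha$ are governed by an operator
on $H^*(G)\simeq\bigwedge^r\R^N$, which may be viewed as the energy of $r$
fermions on a sphere interacting in pairs. Up to sign and an additive
constant, we write this operator as a nonnegative combination of rotation
averages of the operators $K_x^2$, where $K_x$ counts the particles in a
polar cap. Third, we prove that each of these averages is largest on the
class $1$ (Theorem \ref{riesz}). This last statement is a fermionic analogue
of the Riesz rearrangement inequality, and it is what allows $r$ to be
arbitrary.

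Here is the plan of the paper. After the background material of
\S\ref{prelim}, we define the heights $h_\alpha$ in \S\ref{heights} and
compare them for different metrics in \S\ref{metric}. The maximum principle
of \S\ref{maxp} is applied in \S\ref{rearr} to prove the rearrangement
inequality. In \S\ref{pairs} we decompose the pair interaction, and in
\S\ref{conj} we deduce the main theorems. Examples are given in \S\ref{ex},
and products of grassmannians are treated in \S\ref{prod}. We do not prove
the conjectures for general flag varieties.

\section{Preliminaries}
\label{prelim}

\subsection{Arakelov Chow groups}
\label{acg}

Our references are [GS1], [GS2] and [K]. Metrics are smooth and invariant
under complex conjugation. As in [KT], arithmetic ampleness includes
positivity of the curvature. A class $x\in\wh{CH}^p(G)_\R$ has a curvature
form $\om_x$, and a form $\eta$ of type $(p-1,p-1)$, with the usual reality
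conditions, gives a class $a(\eta)$. One has
\[
x\cdot a(\eta)=a(\om_x\eta),\qquad
\om_{a(\eta)}=dd^c\eta=\frac{i}{2\pi}\partial\dbar\eta,\qquad
\adeg\,a(\eta)=\frac12\int\eta ,
\]
where integrals are over $G(\C)$.

Let $H^p=H^{2p}(G(\C),\R)$ and let $L$ be the product with $c_1(M)$. For
$2p\leq d+1$ the primitive subspace $P^p\subset H^p$ is the kernel of
$L^{d+1-2p}$. We identify cohomology classes with forms that are harmonic
for $\om=c_1(\ov M)$. The Arakelov group $CH^p(\ov G)_\R$ consists of those
$x$ for which $\om_x$ is harmonic. We use two known facts (see also [KT],
\S\S 0--1). By [K], the statements (HL) and (HI) are equivalent to the same
statements for the groups $CH^p(\ov G)_\R$. By [KM], Prop.\ 6, there is an
exact sequence
\begin{equation}
\label{exact}
0\longrightarrow H^{p-1}\stackrel{a}\longrightarrow CH^p(\ov G)_\R
\longrightarrow H^p\longrightarrow0 .
\end{equation}

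Let $0\to\ov S\to\ov E\to\ov Q\to0$ be the tautological sequence on $G$,
with the metrics induced by the trivial metric on $E$. The {\em standard}
hermitian line bundle is $\ov M_0=\det\ov S^*$. Our assertions are
unaffected by multiplying $\wh L$ by a positive number, so we assume that
$M=\det S^*$, with an arbitrary metric of positive curvature.

\subsection{Exterior powers}
\label{ext}

Set $n=N-1$, and let $V$ be the space of real functions on
$\{0,\ldots,n\}$, which we also view as polynomials of degree at most $n$ in
a variable $y$. The operators
\[
(\e\phi)(y)=y\,\phi(y-1),\qquad(\f\phi)(y)=(n-y)\,\phi(y+1)
\]
make $V$ an irreducible $\mathfrak{sl}_2$-module. They are adjoint for the
inner product $\sum_y\binom ny\phi(y)\psi(y)$. If $\delta_j$ is the
indicator function of $j$ and $e_j=j!\,\delta_j$, then $\e e_j=e_{j+1}$,
with $e_N=0$. An irreducible module of dimension $2J+1$ is said to have
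{\em spin} $J$.

We regard $W=\bigwedge^rV$ as the space of functions on the subsets
$I=\{i_1<\cdots<i_r\}$ of $\{0,\ldots,n\}$, by means of
$(\phi_1\wedge\cdots\wedge\phi_r)(I)=\det(\phi_a(i_b))$. It is graded by
$\kappa(I)=\sum i_b-\binom r2$. Functions of $I$ also act on $W$ by
multiplication. We need in particular
\[
\nu_y(I)=\#(I\cap\{y\})\qquad\mbox{and}\qquad K_x=\sum_{y\geq x}\nu_y .
\]
An operator $A$ on $V$ induces a derivation $\rho(A)$ and an operator
$\Gamma(A)=\bigwedge^rA$ on $W$. An operator $B$ on $\bigwedge^2V$ induces
$\rho_2(B)$, the sum of its actions on all $\binom r2$ pairs of factors.
Thus
\begin{equation}
\label{twobody}
\rho(A)\rho(A')=\rho(AA')+\rho_2(A\otimes A'+A'\otimes A).
\end{equation}

Let $s_\lambda$, $h_k$ and $p_k$ be the Schur polynomials, complete
symmetric polynomials and power sums in the Chern roots of $S^*$. Sending
$s_\lambda$ to $e_{l_r}\wedge\cdots\wedge e_{l_1}$, where
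$l_i=\lambda_i+r-i$, identifies $\bigoplus_pH^p$ with $W$. Multiplication by
$p_k$ becomes $\rho(\e^k)$, so $L=\rho(\e)$. We put $\Lambda=\rho(\f)$.

For an operator $T$ on $W$, or on a tensor power of $V$, let $T^\natural$ be
its $\mathfrak{sl}_2$-invariant component. This is the average of the
conjugates of $T$ under $SU(2)$, so $\natural$ preserves inequalities
between self-adjoint operators. Representation theory of $\mathfrak{sl}_2$
shows that $[L,T]^\natural=0$, and that $T-T^\natural$ is a commutator with
$L$ whenever $T$ preserves degrees. By Schur's lemma $\rho(A)^\natural$ is
the scalar $\frac rN\Tr A$. The class $1\in H^0$ is an eigenvector of every
$T^\natural$.

\subsection{Racah polynomials}
\label{racah}

For $0\leq k\leq n$ let $\bb_k$ be the operator on $V$ which sends $e_n$ to
$e_{n-k}$ and kills the other $e_j$. The operator $\e^k$ lies in the spin
$k$ component of $\operatorname{End}V$, and $\Tr(\e^k\bb_k)=1$. Therefore
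\[
(\e^k\otimes\bb_k)^\natural=(\bb_k\otimes\e^k)^\natural
=\frac1{2k+1}\sum_iA_i\otimes A_i',
\]
where $\{A_i\}$ and $\{A_i'\}$ are bases of that component, dual under the
trace form. By Racah's formula for the scalar product of tensor operators
([E], \S 7.1), the eigenvalue of this operator on the spin $J$ part of
$V\otimes V$ is
\[
R_J(k)=(-1)^{n+J}
\begin{Bmatrix}\frac n2&\frac n2&J\\[2pt] \frac n2&\frac n2&k\end{Bmatrix}
=\frac{(-1)^k}{N}\,
{}_4F_3\left(\begin{matrix}-J,\ J+1,\ -k,\ k+1\\ 1,\ 1+N,\ 1-N\end{matrix}
\,\Big|\,1\right).
\]
These are the Racah polynomials that occur in [KT]. Write
\[
\Om_k=k(k+1),\qquad c_k=N^2-k^2,\qquad \beta_k=kc_k .
\]
The three term recurrence ([KLS], \S 9.2) and the symmetry of the ${}_4F_3$
in $J$ and $k$ give, for $0\leq J,k\leq n$,
\begin{align}
\label{recJ}
2(2J+1)\Om_kR_J(k)&=\beta_{J+1}(R_J(k)-R_{J+1}(k))
+\beta_J(R_J(k)-R_{J-1}(k)),\\
\label{reck}
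2(2k+1)\Om_JR_J(k)&=\beta_{k+1}(R_J(k)+R_J(k+1))
+\beta_k(R_J(k)+R_J(k-1)).
\end{align}

\section{Heights of primitive classes}
\label{heights}

\begin{defn}
Let $0\neq\alpha\in P^p$ and $m=d-2p$, and let $x\in CH^p(\ov G)_\R$ be a
lift of $\alpha$. The normalized height of $\alpha$ is
\[
h_\alpha(\ov M)=\frac{\adeg(x^2\wh L^{m+1})}{(m+1)\int\alpha^2\om^m}\,.
\]
\end{defn}
This does not depend on $x$, because $\alpha\,\om^{m+1}=0$. By the
Hodge--Riemann relations the denominator has sign $(-1)^p$. The form in the
numerator appears in [KT], \S 1, and a related operator is studied for
general arithmetic varieties in [Z]. The next statement is a variant of
[KT], Theorems 1 and 2.

\begin{prop}
\label{crit}
If $h_\alpha(\ov M)>0$ for every nonzero primitive class $\alpha$, then
{\rm (HL)} and {\rm (HI)} hold for all $p$.
\end{prop}
\pf Let $b_p=\dim H^p$, and consider
$B_p(x,x')=(-1)^p\,\adeg(xx'\wh L^{d+1-2p})$ on $CH^p(\ov G)_\R$. The
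subspace $a(H^{p-1})$ is isotropic. By the classical hard Lefschetz theorem
it meets the radical trivially, and its orthogonal complement is the inverse
image of $P^p$ in (\ref{exact}). The induced form on $P^p$ is positive
definite by hypothesis. Hence $B_p$ is nondegenerate of signature
$(b_p,b_{p-1})$. This gives (HL), since source and target have the same
dimension.

As $B_p(\wh Lx,\wh Lx')=-B_{p-1}(x,x')$, the subspace
$\wh L\,CH^{p-1}(\ov G)_\R$ is nondegenerate with negative index $b_{p-1}$.
So $B_p$ is positive definite on its orthogonal complement, which contains
the kernel of $\wh L^{d+2-2p}$. \qed

Let $\HH_k=1+\frac12+\cdots+\frac1k$, with $\HH_0=0$, and define an operator
on $W$ by
\begin{equation}
\label{defU}
U=\sum_{k=1}^n\HH_k\,\rho(\e^k)\rho(\bb_k).
\end{equation}

\begin{prop}
\label{std}
The restriction of $U^\natural$ to $P^p$ is self-adjoint for the inner
product $(\alpha,\alpha')=(-1)^p\int\alpha\,L^m\alpha'$, and
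$2h_\alpha(\ov M_0)=(\alpha,U^\natural\alpha)/(\alpha,\alpha)$.
\end{prop}
\pf We have $\wh c(\ov S)\wh c(\ov Q)=1+a(\wt c)$, where by [Ma], Th.\ 3.4.1
(see also [T], \S\S 3--4) the Bott--Chern forms are
\[
\wt c_{k+1}=\HH_k\sum_ii\,c_i(\ov S)c_{k-i}(\ov Q)=-\HH_kp_k .
\]
Put $\sum\wh h_j=\wh c(\ov S)^{-1}$. Since $\wh c_j(\ov Q)=0$ for $j>N-r$, we
obtain
\begin{equation}
\label{hrel}
\wh h_j=a\Big(\sum_k\HH_kp_kh_{j-1-k}\Big)\qquad(N-r<j\leq N).
\end{equation}
The classes $\wh s_\lambda=\det(\wh h_{l_i-r+j})_{1\leq i,j\leq r}$ have
invariant, hence harmonic, curvature. They define a splitting $\sigma$ of
(\ref{exact}). Expand $\wh L\,\wh s_\lambda$ by Pieri's rule in $r$
variables. There is a term outside the $r\times(N-r)$ rectangle exactly when
$l_1=n$, and it has indices $(N,l_2,\ldots,l_r)$. Substituting (\ref{hrel})
in its first row replaces the index $N$ by $n-k$, with coefficient
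$\HH_kp_k$. This says that $\wh L\sigma-\sigma L=aU$.

It follows that for $\alpha,\alpha'\in P^p$,
\[
2\,\adeg(\sigma(\alpha)\sigma(\alpha')\wh L^{m+1})
=\sum_{i=0}^m\int\alpha\,L^{m-i}UL^i\alpha' .
\]
If $U$ is replaced by a commutator with $L$, the sum telescopes to zero. It
therefore equals $(m+1)\int\alpha\,L^mU^\natural\alpha'$, and both claims
follow. \qed

\section{Variation of the metric}
\label{metric}

The argument of this section is modelled on the proof that canonical
K\"ahler metrics minimize the Mabuchi energy [Ch]. Consider a smooth path of
K\"ahler forms $\om_t=\om_0+i\partial\dbar\phi_t$, and let $\alpha_t$ be the
$\om_t$-harmonic representative of a class $\alpha\in P^p$. Then
$\mu_t=(-1)^p\alpha_t^2\om_t^m$ is a nonnegative measure of constant mass.

\begin{lemma}
\label{convex}
We have
\[
\frac d{dt}\int\dot\phi_t\,\mu_t\geq
\int(\ddot\phi_t-|\partial\dot\phi_t|^2_{\om_t})\,\mu_t,
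\]
with equality when $p=0$.
\end{lemma}
\pf Drop the subscript $t$ and put $f=\dot\phi$, $\eta=\dot\alpha$. Let
$\xi$ be the $(1,0)$ vector field with $\iota_\xi\om=i\dbar f$, so that
$\xi(f)=|\partial f|^2$, and let $\theta=\iota_\xi\alpha$. Contracting and
differentiating the equation $\alpha\,\om^{m+1}=0$ gives
\begin{equation}
\label{contr}
\theta\,\om^{m+1}=-(m+1)\,i\,\dbar f\wedge\alpha\,\om^m,\qquad
\eta\,\om^{m+1}=\partial\theta\wedge\om^{m+1}.
\end{equation}
In particular $\theta$ is primitive and $\eta\,\om^{m+2}=0$. On primitive
$(p-1,p)$-forms the hermitian product
$\langle\theta,\theta'\rangle=(-1)^pi\int\theta\wedge\ov{\theta'}\,\om^{m+1}$
is positive definite.

The form $\partial f\wedge\alpha^2\om^m$ vanishes for reasons of type.
Contract it with $\xi$ and use the conjugate of (\ref{contr}) to get
\[
|\partial f|^2\alpha^2\om^m-m\,i\,\partial f\wedge\dbar f\wedge\alpha^2\om^{m-1}
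=2\,\partial f\wedge\theta\wedge\alpha\,\om^m
=\frac{2i}{m+1}\,\theta\wedge\ov\theta\,\om^{m+1}.
\]
After an integration by parts, the difference of the two sides of the lemma
is thus
\begin{equation}
\label{diff}
\frac2{m+1}\langle\theta,\theta\rangle+2(-1)^p\int f\alpha\,\eta\,\om^m .
\end{equation}
For $p=0$ both terms vanish.

Let $\zeta$ be the image of the exact form $\eta$ under the Green operator
of $\Delta_\partial$, and let $\Lambda_\om$ be the adjoint of wedging with
$\om$. The form $\zeta$ is real and closed, and $\Lambda_\om^2\zeta=0$
because $\eta\,\om^{m+2}=0$. Set
$\psi=\partial^*\zeta=-i\dbar\Lambda_\om\zeta$. Then $\partial\psi=\eta$.
The K\"ahler identities give
$\Lambda_\om\psi=-\partial^*\Lambda_\om\zeta=-\Lambda_\om\psi$, so $\psi$ is
primitive. By (\ref{contr}) the form $(\theta-\psi)\om^{m+1}$ is
$\partial$-closed, while $\ov\psi$ is $\partial$-exact. Hence
$\langle\theta-\psi,\psi\rangle=0$. Since $\eta=\dbar\,\ov\psi$, Stokes'
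theorem and (\ref{contr}) show that the second term of (\ref{diff}) is
$-\frac2{m+1}\langle\theta,\psi\rangle$. So (\ref{diff}) equals
$\frac2{m+1}\langle\theta-\psi,\theta-\psi\rangle\geq0$. \qed

\begin{prop}
\label{compare}
For every nonzero primitive class $\alpha$,
\[
h_\alpha(\ov M)-h_1(\ov M)\geq h_\alpha(\ov M_0)-h_1(\ov M_0).
\]
\end{prop}
\pf Write $\wh c_1(\ov M)=\wh c_1(\ov M_0)+2\pi a(\phi)$, and let
$\om_0=c_1(\ov M_0)$ and $\varepsilon>0$. By a theorem of Chen ([Ch], see
also [B]), there is a unique smooth path of K\"ahler potentials from
$\phi_0=0$ to $\phi_1=\phi$ such that
\[
(\ddot\phi_t-|\partial\dot\phi_t|^2_{\om_t})\,\om_t^d=\varepsilon\,\om_0^d .
\]
By uniqueness it is invariant under conjugation, so it defines hermitian
line bundles $\ov M_t$. The $dd^c$-lemma provides lifts $x_t=x_0+a(u_t)$ of
$\alpha$ with curvature $\alpha_t$, depending smoothly on $t$. In the
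derivative of $\adeg(x_t^2\wh L_t^{m+1})$ the term containing $\dot u_t$
vanishes, as $\alpha_t\om_t^{m+1}=0$. Therefore
\[
\frac d{dt}\,h_\alpha(\ov M_t)=\pi\int\dot\phi_t\,\mu_t\Big/\int\mu_t .
\]
Let $g(t)=h_\alpha(\ov M_t)-h_1(\ov M_t)$. Lemma \ref{convex} gives
$g''\geq-\pi\varepsilon$. The harmonic form $\alpha_0$ is $U(N)$-invariant,
so $\mu_0$ is a constant multiple of $\om_0^d$ and $g'(0)=0$. Thus
$g(1)\geq g(0)-\pi\varepsilon/2$ for every $\varepsilon>0$. \qed

\section{A maximum principle}
\label{maxp}

This section and the next involve only linear algebra. By a {\em state} we
mean a pair $(\ell,s)$ of real matrices, where $\ell$ has columns
$\ell(0),\ldots,\ell(n)\in\R^2$ and $s$ has rows
$s(0),\ldots,s(n)\in\R^2$. It determines the $2\times2$ matrices
\[
A(x)=\sum_{y\geq x}\ell(y)s(y),\qquad0\leq x\leq N.
\]
A {\em move} replaces $(\ell,s)$ by $(\ell E,E^{-1}s)$. Here $E$ is a
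positive diagonal matrix or one of the elementary matrices $1+tE_{x-1,x}$,
$1+tE_{x,x-1}$ with $t>0$. Diagonal moves change no $A(x)$. The other two
are called {\em moves at $x$}. They change only $A(x)$, to which they add
\begin{equation}
\label{incr}
t\,\ell(x-1)s(x)\qquad\mbox{and}\qquad-t\,\ell(x)s(x-1)
\end{equation}
respectively. In each case the two vectors displayed are not altered by the
move.

For a $2\times2$ matrix $B$ with $B_{11}>0$ let $\Sigma(B)=\det B/B_{11}$.
The sign argument in the next proof resembles the one used for $T$-graphs in
dimer theory [KS].

\begin{lemma}
\label{mp}
Let $A_\tau(x)$, $0\leq\tau\leq T$, be the matrices of a sequence of states
related by moves. Let $C$ be a matrix such that every $A_\tau(x)+C$ has
positive upper left entry. Then the maximum of $\Sigma(A_\tau(x)+C)$ is
attained on the boundary, that is, with $\tau\in\{0,T\}$ or $x\in\{0,N\}$.
\end{lemma}
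\pf Given $B$, a column $a$ and a row $b$, put
$\wt a=a_2-a_1B_{21}/B_{11}$ and $\wt b=b_2-b_1B_{12}/B_{11}$. If $B'=B+ab$,
then
\begin{equation}
\label{schur}
\Sigma(B')-\Sigma(B)=\frac{B_{11}}{B'_{11}}\,\wt a\,\wt b ,
\end{equation}
as one sees by reducing $B$ to diagonal form with unipotent row and column
operations.

The hypothesis is open and the conclusion closed in the initial state and
$C$. We perturb the state so that all $\ell_\tau(y)$ and $s_\tau(y)$ have
nonzero first coordinate. We then perturb $C_{12}$ and $C_{21}$ so that all
$\wt\ell_\tau(y)$ and $\wt s_\tau(y)$ are nonzero, whichever of our matrices
is taken for $B$.

Suppose the maximum is attained at $B=A_\tau(x)+C$ and not on the boundary.
Then there is a move at $x$ before time $\tau$ and another after it. Take
the nearest ones. At all times between them,
\[
A(x+1)+C=B-\ell(x)s(x),\qquad A(x-1)+C=B+\ell(x-1)s(x-1),
\]
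so (\ref{schur}) gives $\wt\ell(x)\wt s(x)>0>\wt\ell(x-1)\wt s(x-1)$. An
intermediate move either rescales these four numbers by positive factors, or
changes at most one of them. Hence their signs stay constant, and
$\wt\ell(x-1)\wt s(x)$ and $-\wt\ell(x)\wt s(x-1)$ have one and the same
sign throughout. By (\ref{incr}) and (\ref{schur}), performing the later
move at $x$ and undoing the earlier one change $\Sigma(B)$ in opposite
directions. This contradicts maximality. \qed

A {\em square} consists of a subset $I'\subset\{0,\ldots,n\}$ with $r-2$
elements and four points $a_1<a_2<a_3<a_4$ of its complement, such that
$a_2=a_1+1$ and $a_4=a_3+1$. Fix a square and put
$I_{ij}=I'\cup\{a_i,a_j\}$. Define polynomials
\[
s_1=\prod_{i\in I_{12}}(y-i),\qquad s_2=\prod_{i\in I'}(y-i).
\]
Let $\ell_1,\ell_2\in V^*$ be the divided differences with nodes $I_{12}$
and $I_{12}\cup\{a_3,a_4\}$. They kill the polynomials of degree at most
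$r-2$ and $r$ respectively, and $\ell_i(s_j)=0$ for all $i,j$.

\begin{prop}
\label{det}
Let $P$ be a totally nonnegative matrix acting on $V$, which takes each
monic polynomial to one of the same degree with positive leading
coefficient. Let $\xi$ be multiplication by the indicator function of
$\{y\geq x\}$, and $Y=P\xi P^{-1}$. Then
\[
\ell_1(Ys_2)\,\ell_2(Ys_1)\geq\ell_1(Ys_1)\,\ell_2(Ys_2).
\]
\end{prop}
\pf The $\ell_i$ and $s_j$ form a state. By the Loewner--Whitney theorem
(see [FZ]), an invertible totally nonnegative matrix is a product of
matrices of moves. Apply to our state a factorization of $P$, followed by
one of the totally nonnegative Pascal matrix $\big(\binom ij\big)$. When the
first factorization is complete, $A(x)=(\ell_i(Ys_j))$. So it suffices to
show that $\det A_\tau(x)\leq0$ for all $\tau$ and $x$. We list the boundary
values.

\smallskip\noindent
(a) For $x\in\{0,N\}$ we have $A=0$.

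\smallskip\noindent
(b) For $\tau=0$ we have $A_{11}=0$, $A_{12}=\xi(a_2)-\xi(a_1)\geq0$ and
$A_{21}=\xi(a_4)-\xi(a_3)\geq0$, while $A_{22}$ is the divided difference
$\xi[a_1,a_2,a_3,a_4]$. This is zero if $\xi$ is constant on the $a_i$. When
$\xi$ takes the values $(0,1,1,1)$, $(0,0,0,1)$ or $(0,0,1,1)$, it is
respectively
\[
\tfrac1{(a_3-a_1)(a_4-a_1)},\qquad\tfrac1{(a_4-a_1)(a_4-a_2)},\qquad
\tfrac1{(a_4-a_1)(a_4-a_2)}-\tfrac1{(a_3-a_1)(a_3-a_2)} .
\]
In all cases $A_{22}\leq A_{12}+A_{21}$.

\smallskip\noindent
(c) For $\tau=T$ the state consists of the coordinates of $\ell_i$ and $s_j$
in the basis $\varphi_k=P\binom yk$, where $\varphi_k$ has degree $k$ and
positive leading coefficient. Comparing degrees gives
$A_{12}=A_{21}=A_{22}=0$. Only $k=r-1$ and $k=r$ contribute to $A_{11}$, and
their contributions add up to $\ell_1(s_1)=0$. So $A_{11}=0$ unless $x=r$,
in which case it is a positive multiple of $\ell_1(\varphi_r)$. This in turn
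is a positive multiple of the minor of the totally nonnegative matrix
$(\varphi_k(i))$ with rows $I_{12}$ and columns $0,\ldots,r-2,r$. Thus
$A_{11}\geq0$.

\smallskip
Apply Lemma \ref{mp} to the state formed by $(0,\ell_1)$ and $(0,-s_1)$,
with $C=\operatorname{diag}(1,0)$. Here $\Sigma=-A_{11}$, so $A_{11}\geq0$
for all $\tau$ and $x$. We may therefore apply the lemma to the original
state, with
$C=\varepsilon\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$ and
$\varepsilon>0$. By (a)--(c) we have $\det(A+C)\leq0$ on the boundary, hence
everywhere. Now let $\varepsilon\to0$. \qed

\section{A rearrangement inequality}
\label{rearr}

A classical rearrangement inequality says that among the subsets of the
sphere with given area, a cap maximizes the mean square of the area of
intersection with a randomly placed cap. The following theorem is an
analogue for $W$.

\begin{thm}
\label{riesz}
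For all $r$, $N$ and $x$, the largest eigenvalue of $(K_x^2)^\natural$ on
$W$ is its eigenvalue on the class $1$.
\end{thm}
Inequalities of this flavor for a single particle are due to Lieb and
Solovej [LS]. Our method is different: we add a commutator with $L$ to
$K_x^2$ so that the Perron--Frobenius theorem applies. The commutator is
built from a supermodular function; see [BH] for the role of such functions
in classical rearrangement.

\medskip
\pf Write $\vartheta=K_x^2$. Let $v=1\wedge y\wedge\cdots\wedge y^{r-1}$, so
that $v(I)>0$ is the Vandermonde determinant of $I$.

\medskip\noindent
{\bf Step 1.} For $0\leq p<q\leq1$ define a matrix $P=P_{p,q}$ by
\[
\sum_jP(i,j)z^j=(1-q+qz)^i(1-p+pz)^{n-i}
=\sum_k\binom ik(q-p)^k(z-1)^k(1-p+pz)^{n-k}.
\]
For $q<1$, the matrix $P_{0,q}$ is the Pascal matrix with its rows and
columns rescaled by positive numbers. The same holds for $P_{p,1}$, $p>0$,
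after reversing the order of rows and columns. So
$P_{p,q}=P_{p/q,1}P_{0,q}$ is totally nonnegative. Expanding in powers of
$z-1$ shows that $P$ preserves the degree $k$ of a polynomial and multiplies
its leading coefficient by $(q-p)^k$. Thus Proposition \ref{det} applies to
$P$.

For a function $\psi$ of $I$, define $\mathbf P\psi$ by
\[
\Gamma(P)(\psi v)=(q-p)^{\binom r2}(\mathbf P\psi)\,v .
\]
Then $\mathbf P1=1$. By the Cauchy--Binet formula applied to the sum over
$k$ above, $\mathbf P\psi$ is a polynomial in $p$ and $q$, and
\begin{equation}
\label{taylor}
\mathbf P\psi\equiv\psi_0(p)+(q-p)\big(\psi_1(p)+\psi_2(p)\kappa\big)
\pmod{(q-p)^2}
\end{equation}
with the $\psi_i$ independent of $I$.

Let $Z=p(1-p)\partial_p+q(1-q)\partial_q$. The generating function gives
\begin{gather*}
(\e-y)P=-(q-p)\partial_qP,\qquad(\f-n+y)P=(q-p)\partial_pP,\\
ZP(i,j)=(j-qi-p(n-i))P(i,j).
\end{gather*}
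Passing to $r\times r$ minors, we obtain $Lv=\kappa v$,
$\Lambda v=(d-\kappa)v$ and
\begin{gather}
\label{back}
[L,\mathbf P\psi]\,v=-(q-p)(\partial_q\mathbf P\psi)\,v,\qquad
[\Lambda,\mathbf P\psi]\,v=(q-p)(\partial_p\mathbf P\psi)\,v,\\
\label{rot}
Z\,\mathbf P\psi=\mathbf P(\kappa\psi)-(pd+(q-p)\kappa)\,\mathbf P\psi .
\end{gather}
In particular $\mathbf P\kappa=pd+(q-p)\kappa$. Put
$f=f_{p,q}=\mathbf P\vartheta$, fix any subset $I_0$, and define
\[
g(I)=\iint_{0<p<q<1}\frac{f(I)-f(I_0)}{q-p}\,dp\,dq .
\]
The integrand is a polynomial by (\ref{taylor}).

\medskip\noindent
{\bf Step 2.} We claim that $g$ is supermodular: for every square,
\[
\Delta g:=g(I_{13})+g(I_{24})-g(I_{14})-g(I_{23})\geq0 .
\]
With the notation of \S\ref{maxp}, set
\[
u=1\wedge y\wedge\cdots\wedge y^{r-3}\wedge s_2\wedge s_1
=(\kappa-\kappa(I_{12}))\,v .
\]
Let $\chi\in W^*$ be the wedge product of the evaluations at the points of
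$I'$, in increasing order, with $\ell_1\wedge\ell_2$, divided by the
Vandermonde determinant $v'$ of $I'$. For any function $\psi$ and any
operator $Y$ on $V$ we have
\begin{gather}
\label{chi1}
\chi(v)=\chi(\kappa v)=0,\qquad\chi(\psi u)=\Delta\psi,\\
\label{chi2}
\chi(\rho(Y)^2u)=2\,\ell_1(Ys_2)\ell_2(Ys_1)-2\,\ell_1(Ys_1)\ell_2(Ys_2).
\end{gather}
Indeed, the first equalities hold because $\ell_2$ kills polynomials of
degree at most $r$. Next, for $i\leq2$ the alternating function $u$ has the
value $v's_2(a_i)s_1(a_j)$ at $(I',a_i,a_j)$. This vanishes for $j\leq2$,
while $\ell_1(\delta_{a_i})s_2(a_i)=(-1)^i$ and
$\ell_2(\delta_{a_j})s_1(a_j)=(-1)^j$ for $j\geq3$. This proves
(\ref{chi1}). Finally, all $r$ linear forms defining $\chi$ kill $s_1$ and
$s_2$. So the only terms of $\rho(Y)^2u$ that contribute are those in which
$Y$ acts on both, and (\ref{chi2}) follows.

Take $Y=P\xi P^{-1}$ as in Proposition \ref{det}, so that
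$\rho(Y)^2=\Gamma(P)\vartheta\Gamma(P)^{-1}$. By the formula for
$\mathbf P\kappa$ and (\ref{rot}),
\[
\rho(Y)^2u
=\mathbf P\Big(\Big(\frac{\kappa-pd}{q-p}-\kappa(I_{12})\Big)\vartheta\Big)v
=fu+\frac{Zf}{q-p}\,v .
\]
Apply $\chi$ and put $\Phi(p,q)=\chi(fv)$. Proposition \ref{det} yields
\begin{equation}
\label{point}
\frac{\Delta f}{q-p}+\frac{Z\Phi}{(q-p)^2}\geq0 .
\end{equation}
The vector field $(q-p)^{-2}Z$ has divergence zero, so the second term is
the divergence of $\Phi(q-p)^{-2}Z$. By (\ref{taylor}) and (\ref{chi1}),
$\Phi(q-p)^{-2}$ is a polynomial. Moreover $Z$ is tangent to the three sides
of the triangle $0\leq p\leq q\leq1$. Hence the second term has integral
zero, and integrating (\ref{point}) proves the claim.

\medskip\noindent
{\bf Step 3.} Let $T=[L,[\Lambda,g]]$. Since $g$ commutes with
$[L,\Lambda]$, we also have $T=[\Lambda,[L,g]]$, so $T$ is self-adjoint. Its
off-diagonal entries can only join the subsets $I_{14}$ and $I_{23}$ of a
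square. There $L\Lambda$ and $\Lambda L$ have the same positive entry, and
the entry of
\[
T=L\Lambda g-Lg\Lambda-\Lambda gL+g\Lambda L
\]
is that number times $-\Delta g$. By Step 2, the off-diagonal entries of
$\vartheta-T$ are nonnegative.

We now compute $Tv$. By (\ref{back}), $[\Lambda,g]v=g'v$, where
\[
g'=\iint\partial_pf\,dp\,dq=c-\int_0^1f_{0,q}\,dq,\qquad
c=\int_0^1f_{q,q}\,dq .
\]
Here $c$ is independent of $I$, by (\ref{taylor}). Using (\ref{back}) again,
and $f_{0,1}=\vartheta$, we find
\[
[L,g']v=\Big(\int_0^1q\,\partial_qf_{0,q}\,dq\Big)v=(\vartheta-c+g')\,v .
\]
As $Lv=\kappa v$ and $[\Lambda,g]$ lowers degrees by one,
\[
Tv=L(g'v)-(\kappa+1)g'v=[L,g']v-g'v=(\vartheta-c)\,v .
\]
So $v$ is a positive eigenvector of $\vartheta-T$ with eigenvalue $c$. The
Perron--Frobenius theorem gives $\vartheta-T\leq c$, and therefore
$\vartheta^\natural=(\vartheta-T)^\natural\leq c$.

Finally $\vartheta-T$ preserves degrees, so it acts by $c$ on each
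homogeneous component of $v$. Because $Lv=\kappa v$, these components span
the $\mathfrak{sl}_2$-module generated by $1$. Hence
$\vartheta^\natural1=c\cdot1$. \qed

\section{Decomposing the pair interaction}
\label{pairs}

By (\ref{twobody}), the operator $U^\natural$ differs by a scalar from
$\rho_2(U_2^\natural)$, where
$U_2=\sum_k\HH_k(\e^k\otimes\bb_k+\bb_k\otimes\e^k)$ does not depend on $r$.
The spins occurring in $\bigwedge^2V$ are
\[
u_0<u_1<\cdots<u_m=N-2,\qquad u_i=u_0+2i,\quad u_0\in\{0,1\},
\]
and $U_2^\natural$ acts on spin $J$ by $-w_J$, where
$w_J=-2\sum_k\HH_kR_J(k)$. Our aim is to express $U_2^\natural$ through the
operators $M_x=\binom{K_x}2^\natural$. We first compute with adjacent pairs
of sites.

\begin{lemma}
\label{adj}
For $1\leq y\leq n$ we have
$(\nu_{y-1}\nu_y)^\natural=M_{y-1}-2M_y+M_{y+1}$ on $W$. Moreover $M_0$ is a
scalar, $M_0-M_1=r(r-1)/N$, and $M_n=M_N=0$.
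\end{lemma}
\pf The second difference of $\binom{K_y}2$ is
$\nu_{y-1}\nu_y+(\nu_{y-1}-\nu_y)K_{y+1}$. Let $A$ and $A'$ send $e_y$ to
$e_{y-1}$ and $e_{y+1}$ respectively, and kill the other $e_j$. Then
$[L,\rho(A)]=\nu_y-\nu_{y-1}$, $[L,K_{y+1}]=-\rho(A')$ and
$\rho(A)\rho(A')=0$. Hence $(\nu_y-\nu_{y-1})K_{y+1}=[L,\rho(A)K_{y+1}]$,
which is killed by $\natural$. The rest follows from
$M_0-M_1=(r-1)\nu_0^\natural$ and the definitions. \qed

For $t<\Om_N$ define
\[
D(t)=\frac1N\prod_{j=N,N+2,\ldots}\frac{1-t/\Om_{j+1}}{1-t/\Om_j}\,,\qquad
F(t)=(\Om_{N-1}-t)(\Om_N-t)D(t),
\]
and put $D_J=D(\Om_J)$. Since $\Om_j-\Om_J=(j-J)(j+J+1)$, the product
$D_{J-1}D_J$ telescopes:
\begin{equation}
\label{DD}
D_0=1/N,\qquad D_{J-1}D_J=1/c_J\quad(1\leq J\leq n).
\end{equation}
The zeros and poles of $D$ interlace, so each partial product has the form
$b+\sum b_j/(\Om_j-t)$ with $b,b_j>0$ and $j\geq N$. Multiplying by the
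quadratic factor and passing to the limit, we see that {\em all derivatives
of $F$ of order at least two are nonnegative} on $t<\Om_N$.

Write the Legendre polynomial of degree $J$ as
\begin{equation}
\label{leg}
\operatorname{Leg}_J(\cosh\tau)=\sum_u\pi_J(u)e^{u\tau}
=\sum_k\frac{\sinh^{2k}(\tau/2)}{k!^2}\prod_{i<k}(\Om_J-\Om_i).
\end{equation}
Here $\pi_J(i-j)=4^{-J}\binom{2i}i\binom{2j}j$ for $i+j=J$ and $i,j\geq0$,
and $\pi_J(u)=0$ otherwise. One checks at once that
\begin{equation}
\label{pirec}
c_{J+1}\pi_{J+1}(u)-c_J\pi_{J-1}(u)=(N^2-u^2)(\pi_{J+1}(u)-\pi_{J-1}(u)).
\end{equation}
Since $\sum_u\pi_J(u)=1$, induction from $J=0,1$ using (\ref{DD}) and
(\ref{pirec}) gives $\sum_u\pi_J(u)/(N^2-u^2)=D_J/N$.

\begin{lemma}
\label{eig}
Let $u=2y-N$. On the spin $J$ part of $\bigwedge^2V$, the operator
$(\nu_{y-1}\nu_y)^\natural$ acts by $2\pi_J(u)/(D_J(N^2-u^2))$.
\end{lemma}
\pf The operator $\nu_{y-1}\nu_y$ is the projection on a unit vector $z_y$
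proportional to $e_{y-1}\wedge e_y$, which has weight $u$ (the weights of
spin $J$ being $-J,\ldots,J$). The eigenvalue sought is $q_y/(2J+1)$, where
$q_y$ is the squared length of the spin $J$ component of $z_y$. It vanishes
if $|u|>J$. We have
\[
\sqrt{y(N-y)}\,Lz_y=\sqrt{(y+1)(N-y-1)}\,\Lambda z_{y+1}.
\]
Taking lengths of spin $J$ components, we get
\[
y(N-y)(J-u)(J+u+1)\,q_y=(y+1)(N-y-1)(J+u+2)(J-u-1)\,q_{y+1}.
\]
So $(N^2-u^2)q_y$ is proportional to $\pi_J(u)$. By Lemma \ref{adj} the
eigenvalues sum over $y$ to $2/N$, and this fixes the constant. \qed

For $0\leq l\leq m$ we introduce the Newton polynomials
\[
B_l(t)=\prod_{i=0}^{l-1}(t-\Om_{u_i+1}),\qquad
C_l(t)=\prod_{i=1}^{l}(t-\Om_{u_i}).
\]

\begin{lemma}
\label{newton}
Let $S=\sum_{l<m}\sigma_lB_l$ be the polynomial determined by
\[
S(\Om_J)=\frac{w_{J+1}-w_{J-1}}{(2J+1)D_J}\qquad
\mbox{for }J=u_0+1,\ldots,u_{m-1}+1 .
\]
Then $\sigma_l\geq0$ for all $l$.
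\end{lemma}
\pf We begin with a recurrence for $w_J$. On functions of $k$, let
$\mathcal X$ be multiplication by $\Om_k$, and let $\mathcal Y$ be the
difference operator for which (\ref{reck}) reads $\mathcal YR_J=\Om_JR_J$.
Note that $\beta_k+\beta_{k+1}=(2k+1)(N^2-\Om_k-1)$. Apply
\[
2[\mathcal X,\mathcal Y]+2\mathcal Y+4\mathcal X-2(N^2-1)
\]
to $R_J$, computing once from the definitions and once by (\ref{recJ}). The
result is
\begin{multline}
\label{struct}
\beta_k(R_J(k-1)+R_J(k))-\beta_{k+1}(R_J(k)+R_J(k+1))\\
=\frac{2\Om_J}{2J+1}\big(c_{J+1}R_{J+1}(k)-c_JR_{J-1}(k)\big).
\end{multline}
Let $d_J=\sum_kR_J(k)$. Summing (\ref{struct}) gives
$c_{J+1}d_{J+1}=c_Jd_{J-1}$ for $1\leq J\leq n$. Since $c_N=0$, we get
$d_J=0$ for $J\equiv N$ (mod 2). Directly, $d_0=1/N$ for odd $N$ and
$d_1=N/(N^2-1)$ for even $N$. So $d_J=D_J$ for $J\not\equiv N$, and for such
$J$ equation (\ref{recJ}) gives $2\sum_k\Om_kR_J(k)=(N^2-\Om_J-1)D_J$.

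Now multiply (\ref{struct}) by $\HH_k$ and sum by parts. The left side
becomes
\[
\sum_{k=1}^nc_k(R_J(k-1)+R_J(k))=\sum_{k=0}^n(2N^2-2\Om_k-1)R_J(k)-N
=(N^2+\Om_J)D_J-N .
\]
Thus for $J\not\equiv N$ and $1\leq J\leq n$,
\begin{equation}
\label{wrec}
c_Jw_{J-1}-c_{J+1}w_{J+1}=(2J+1)D_J\Theta_J,\qquad
\Theta_J=1+\frac{N^2-N/D_J}{\Om_J}\,.
\end{equation}
Writing $S_J=S(\Om_J)$, we deduce that $w_{J-1}=D_J(\Theta_J+c_{J+1}S_J)$,
and for $J<n$ that $w_{J+1}=D_J(\Theta_J+c_JS_J)$.

For $J=u_1,\ldots,u_m$ we now have two expressions for $w_J$. Equating them
and using (\ref{DD}) gives
\begin{equation}
\label{system}
\frac{c_{J+1}c_{J-1}S_{J-1}-c_Jc_{J+2}S_{J+1}}{2J+1}
=\frac{c_J\Theta_{J+1}-c_{J+1}\Theta_{J-1}}{2J+1}\,.
\end{equation}
We have $F(\Om_J)=c_Jc_{J+1}D_J$ and $\Om_{J-1}\Om_{J+1}=\Om_J(\Om_J-2)$, so
the right side is
\[
1+2N\,\frac{F(\Om_J)-N(N^2-1-\frac32\Om_J)}{\Om_J(\Om_J-2)}
=1+2N\,F[0,2,\Om_J].
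\]
The last equality holds as $F(0)=N(N^2-1)$ and $F(2)=N(N^2-4)$. By the
positivity of the derivatives of $F$, the polynomial which interpolates
these values has nonnegative coefficients in the basis
$C_0,\ldots,C_{m-1}$.

For any polynomial $S$, the numerator on the left of (\ref{system}) is odd
under $J\mapsto-1-J$. So the left side is a polynomial $\mathcal BS$ in
$t=\Om_J$. For $l<m$, the polynomial $\mathcal BB_l$ has leading term
$-2(l+1)t^{l+1}$. It vanishes at $J=u_1,\ldots,u_{l-1}$, and if $l\geq1$ it
is negative at $J=u_l$. Hence
\[
\mathcal BB_l=\sum_{|i-l|\leq1}b_{il}C_i,\qquad b_{il}\leq0\mbox{ for }i\neq l.
\]
At $J=n$ its value is $(2N+1)B_l(\Om_N)>0$. Putting $z_i=C_i(\Om_n)>0$, we
conclude that $\sum_{i\in\mathcal N}z_ib_{il}$ is positive if
$l\in\mathcal N$ and nonpositive otherwise, for any
$\mathcal N\subset\{0,\ldots,m-1\}$.

By (\ref{system}), $\sum_lb_{il}\sigma_l\geq0$ for each $i<m$. If
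$\mathcal N=\{l:\sigma_l<0\}$ were nonempty, we would have
$\sum_{i\in\mathcal N}z_i\sum_lb_{il}\sigma_l<0$, which is absurd. \qed

\begin{prop}
\label{decomp}
There is a convex sequence $\gamma_1,\ldots,\gamma_n$ such that
$U_2^\natural=-\sum_y\gamma_y(\nu_{y-1}\nu_y)^\natural$ on $\bigwedge^2V$.
\end{prop}
\pf Regard a sequence $\gamma$ as a function of $u=2y-N$. Let $w_J^\gamma$
be the eigenvalue of $\sum\gamma_y(\nu_{y-1}\nu_y)^\natural$ on spin $J$,
and let $\Pi_J=\sum_u\gamma(u)\pi_J(u)$. Lemma \ref{eig}, (\ref{DD}) and
(\ref{pirec}) give
\begin{equation}
\label{wgamma}
\frac{w_{J+1}^\gamma-w_{J-1}^\gamma}{(2J+1)D_J}
=2\,\frac{\Pi_{J+1}-\Pi_{J-1}}{2J+1}\,.
\end{equation}
Take $\gamma^{(l)}(u)=\prod_{i=0}^l(u^2-u_i^2)$. This sequence vanishes for
$|u|\leq u_l$, and for $|u|\geq u_l$ it is a product of nonnegative
increasing convex functions of $|u|$. So it is convex. By (\ref{leg}), the
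corresponding $\Pi_J$ is a polynomial in $\Om_J$ of degree $l+1$ with
positive leading coefficient, and it vanishes at $J=u_0,\ldots,u_l$. Hence
(\ref{wgamma}) is a positive multiple of $B_l(\Om_J)$.

By Lemma \ref{newton}, some nonnegative combination $\gamma$ of the
$\gamma^{(l)}$ makes $w_J-w_J^\gamma$ independent of $J\in\{u_0,\ldots,u_m\}$.
The constant sequence $1$ has $w^1_J=2/N$, so adding a constant to $\gamma$
completes the proof. \qed

\section{The standard conjectures}
\label{conj}

\begin{thm}
\label{ineq}
Let $\ov M$ be a hermitian line bundle with positive curvature on $G(r,N)$.
Then $h_\alpha(\ov M)\geq h_1(\ov M)$ for every nonzero primitive class
$\alpha$.
\end{thm}
\pf Apply $\rho_2$ to Proposition \ref{decomp}, use Lemma \ref{adj} and sum
by parts. Since $K_x^\natural$ is a scalar, we obtain
\[
U^\natural=\mbox{constant}-\frac12\sum_{x=2}^{N-2}
(\gamma_{x-1}-2\gamma_x+\gamma_{x+1})\,(K_x^2)^\natural .
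\]
The coefficients in the sum are nonnegative. By Theorem \ref{riesz}, the
least eigenvalue of $U^\natural$ is therefore its eigenvalue on $1$.
Proposition \ref{std} gives $h_\alpha(\ov M_0)\geq h_1(\ov M_0)$, and
Proposition \ref{compare} extends this to $\ov M$. \qed

\begin{thm}
\label{main}
Let $\ov M$ be a hermitian line bundle with positive curvature on $G(r,N)$.
The statements {\rm (HL)} and {\rm (HI)} hold for all $p$ with $2p\leq d+1$
if and only if $\adeg(\wh c_1(\ov M)^{d+1})>0$.
\end{thm}
\pf The condition is (HI) for $p=0$. If it holds, then $h_1(\ov M)>0$, and
we conclude by Theorem \ref{ineq} and Proposition \ref{crit}. \qed

\begin{cor}
The conjectures of Gillet and Soul\'e hold for every arithmetically ample
line bundle on $G(r,N)$. The statements {\rm (HL)} and {\rm (HI)} also hold
for $\ov M_0$.
\end{cor}
\pf In both cases some power $\ov M^k$ is generated by sections of norm at
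most $1$. Effective cycles then have nonnegative height ([BoGS],
Prop.\ 3.2.4). If $s\neq0$ is such a section, then $k$ times the height of
$G$ is the height of $\operatorname{div}s$ plus $-\int\log\|s\|\,\om^d$,
which is positive. \qed

\section{Examples}
\label{ex}

The numbers $w_J$ are computed downwards from $J=N-2$ by (\ref{wrec}), and
the symmetric sequence $\gamma$ is then found from Lemma \ref{eig}. The
first cases are as follows.

\begin{center}
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|c|c|c|}\hline
$N$ & $w_{u_0},\ldots,w_{u_m}$ & $\gamma_1,\ldots,\gamma_{N-1}$\\ \hline
4 & $\frac23,\ \frac{11}{15}$ & $\frac32,\ \frac43,\ \frac32$\\
5 & $\frac{53}{90},\ \frac{93}{140}$ &
$\frac{125}{72},\ \frac{53}{36},\ \frac{53}{36},\ \frac{125}{72}$\\
6 & $\frac{23}{45},\ \frac{337}{630},\ \frac{193}{315}$ &
$\frac{1057}{540},\ \frac{439}{270},\ \frac{23}{15},\ \frac{439}{270},\
\frac{1057}{540}$\\ \hline
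\end{tabular}
\end{center}

On $G(2,4)$ the primitive classes are the multiples of $1$ and of
$\alpha=s_2-s_{1,1}$, which generate the modules of spin $2$ and $0$. Here
$U^\natural$ acts on spin $J$ by $\frac{13}6-w_J$, so
\[
h_1(\ov M_0)=\frac{43}{60},\qquad h_\alpha(\ov M_0)=\frac34 .
\]
The first value corresponds to the height $43/6$ of the Pl\"ucker quadric.
By Proposition \ref{compare}, $h_\alpha\geq h_1+\frac1{30}$ for every metric
of positive curvature on $\det S^*$. If the standard norm is multiplied by
$e^c$, then (HL) and (HI) hold for all $p$ exactly when $c<43/60$, although
the coordinate points have negative height as soon as $c>0$.

\section{Products of grassmannians}
\label{prod}

\begin{thm}
Theorems \ref{ineq} and \ref{main} hold for any finite product of
grassmannians over $\Spec\Z$ and any hermitian line bundle on it with
positive curvature.
\end{thm}
\pf The facts recalled in \S\ref{acg}, and Proposition \ref{crit}, are valid
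for arithmetic varieties with a cellular decomposition. The line bundle is
$\bigotimes_i(\det S_i^*)^{k_i}$ with all $k_i>0$, and we let $\ov M_0$
carry the product of the standard metrics. This metric is homogeneous, so
Proposition \ref{compare} holds with the same proof.

The cohomology is the tensor product of those of the factors, and
$L=\sum k_iL_i$. For the product of the splittings used in Proposition
\ref{std} one has $U=\sum k_iU_i$. Writing $U_i-U_i^\natural=[L_i,T_i]$, we
get
\[
U-\sum_ik_iU_i^\natural=\Big[L,\sum_iT_i\Big].
\]
So Proposition \ref{std} holds with $\sum k_iU_i^\natural$ in place of
$U^\natural$. The least eigenvalue of this operator is its eigenvalue on
$1$, because that is true on each factor. The proofs of \S\ref{conj} now
apply. \qed

\noindent
{\bf Remark.} For a product of projective spaces each $U_i^\natural$ is a
scalar, so $h_\alpha(\ov M_0)=h_1(\ov M_0)$ for all $\alpha$. Thus the
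inequality cannot be improved for products, in any codimension.

\end{document}
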